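# Exact Inference for Pairwise Graphical Models with Score Matching Flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Confidence intervals for the edges of non-Gaussian graphical models usually rest on a normal approximation and on sparsity, partly because the normalizing constant is intractable. We show that finite-sample intervals can be obtained instead, at no cost in rate. Score matching defines a vector field on the sample space. Along its integral curves one sufficient statistic moves and the others stay fixed. Conditioning on the curve through the data leaves a one-parameter family on an interval of the real line, and hence an exact pivot. Let $s$ be the number of parameters attached to a node. Under conditions on the design, and without any sparsity, the resulting interval has length $O(n^{-1/2})$ whenever $s\le(1-\epsilon)n$. When $s=o(n)$, a variant attains the information bound of the node-conditional likelihood. When $s$ exceeds $n$, a modified flow gives finite-sample coverage under a sparsity bound $m$ alone, with length of the minimax order $n^{-1/2}+m\log s/n$. Simultaneous inference for all edges follows.

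**Keywords:** conditional inference, exact confidence intervals, generalized score matching, high-dimensional inference, probabilistic graphical models

## 1. Introduction

An undirected graphical model describes the conditional independence structure of a random vector $X\in\mathcal X^p$. We consider pairwise exponential families,

$$
\log p(x)=\sum_{a}\sum_{k\le K}\theta_a^{(k)}t_a^{(k)}(x_a)+\sum_{a<b}\sum_{l\le L}\theta_{ab}^{(l)}t_{ab}^{(l)}(x_a,x_b)+\sum_a h_a(x_a)-\Psi(\theta),\tag{1}
$$

where $\mathcal X$ is an open interval and $K,L$ are fixed. An edge is absent when all of its parameters vanish. Given $n$ independent observations, we want confidence intervals for these parameters.

In the Gaussian model there is an exact test for an edge, based on the partial correlation. It needs no sparsity and has power at distance $n^{-1/2}$ even when $p$ is a fixed fraction of $n$. In the general model (1), $\Psi$ cannot be evaluated. Yu, Gupta, and Kolar (2020) used score matching to construct asymptotically valid intervals. They require $(m\log p)^2=o(n)$, where $m$ is a sparsity level, together with a sparse or $\ell_1$-bounded row of the inverse Hessian. This leaves open whether exactness and freedom from sparsity are special to the Gaussian case. We show that they are not.

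### 1.1 Main Contribution

Write $s=K+L(p-1)$. We give one construction with the following properties.

1. **Exact coverage** (Theorem 1). The interval has its nominal coverage for every sample size and parameter value. Only smoothness and a rank condition are used.
2. **Dense graphs** (Theorem 2). Its length is $O(n^{-1/2})$ for $s\le(1-\epsilon)n$. It is computed from one ordinary differential equation, with no sampling from the model.
3. **Sparse graphs** (Theorem 5). For larger $s$, coverage holds in finite samples under a sparsity bound alone. The length is $O(n^{-1/2}+m\log s/n)$.
4. **Efficiency** (Theorems 7 and 8). For $s=o(n)$, the interval matches the classical score matching interval. A variant attains the information bound of the node-conditional likelihood.

The statements about length use assumptions on the design. The statements about coverage do not.

### 1.2 Related Work

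Score matching is due to Hyvärinen (2005). Lin, Drton, and Shojaie (2016) and Yu, Drton, and Shojaie (2019) developed it for graphical models, and Smedira et al. (2026) give finite-sample estimation bounds. Kume and Walker (2026) and Nagai and Yano (2026) reduce its variance through other Stein estimating equations. Asymptotic inference for edges of sparse Gaussian models was developed by Ren et al. (2015). The closest work to ours is Yu, Gupta, and Kolar (2020).

Without sparsity, the normal approximation of Portnoy (1988) for exponential families needs $s^2=o(n)$. Koltchinskii (2022) reaches $s\le n^a$, $a<1$, in log-concave families by iterating the parametric bootstrap. Sur and Candès (2019) treat proportional dimension for logistic regression with Gaussian covariates. These results are asymptotic.

Conditioning on the nuisance statistics is the classical route to exactness (Lehmann and Romano, 2005). It leads to a distribution on a high-dimensional manifold. That distribution can be explored by Markov chains (Diaconis, Holmes, and Shahshahani, 2013), in which case power depends on mixing. Barber and Janson (2022) condition approximately. Directional tests (Davison et al., 2014) integrate a saddlepoint approximation along a line, and are exact in chordal Gaussian models (Di Caterina, Reid, and Sartori, 2021). We condition on a curve in the sample space, where the density is known exactly. The main work is to show that this much finer conditioning retains the information about the edge.

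Several ingredients are borrowed. Our basic vector field is the covering field of Malliavin calculus (Malliavin and Thalmaier, 2006). Weighting an orbit by its Jacobian is known in Monte Carlo (Liu and Sabatti, 2000; Neklyudov and Welling, 2022). The relaxed field smooths the program of Javanmard and Montanari (2014). Section 5 uses penalized $\ell_1$ recovery as in Juditsky and Nemirovski (2011), and bounds the bias through a known sparsity level in the spirit of Gautier and Tsybakov (2011). The last part of Lemma 9 is a form of a result of Yaskov (2016), proved by the barrier method of Batson, Spielman, and Srivastava (2012).

### 1.3 Notation

Primes denote derivatives in the scalar variable $y$, and $\circ$ is the entrywise product. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_F$ is the Frobenius norm. Positive constants $c,C$ depend only on the constants in the assumptions and may change between lines. Results about length hold for $n\ge C$.

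### 1.4 Organization of the Paper

Section 2 gives background and Section 3 describes the procedure. Section 4 establishes its coverage and length. Sections 5, 6, and 7 treat sparse graphs, simultaneous inference, and efficiency. Section 8 concludes, and the appendix contains the technical proofs.

## 2. Background

### 2.1 Exponential Family Pairwise Graphical Models

Fix a node $a$ and let $Z=X_{-a}$. Map $X_a$ to a variable $Y\in\mathbb R$ by a smooth increasing bijection. Under (1), the conditional density of $Y$ has the form

$$
q(y\mid z)\propto\exp\{\theta^{*\top}\varphi(y,z)+h(y)\},\qquad \theta^*\in\mathbb R^s .
$$

We assume throughout that $\varphi$ is $C^2$ in $y$ and that $h$ is $C^1$. The target is $\beta^*=e^\top\theta^*$ for a given vector $e$ with $\|e\|_2\le1$. Coordinate vectors give the edge parameters. From now on, $Y\in\mathbb R^n$ denotes the vector of observations and $Z_1,\dots,Z_n$ the corresponding covariates.

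If the bijection satisfies $dx_a/dy=\omega(x_a)$, then differentiation in $y$ is the operator $\omega\,\partial_{x_a}$. Choosing the bijection thus amounts to choosing the weight $\omega^2$ in generalized score matching.

### 2.2 Score Matching

Let $\psi=\theta^{*\top}\varphi'+h'$ and $\mathcal Af=f'+\psi f$. Integration by parts gives $\mathbb E\,\mathcal A\varphi'=0$ under the assumptions of Section 4. For $y\in\mathbb R^n$, let $D_r(y)$ be the $n\times s$ matrix with rows $\partial_y^r\varphi(y_i,Z_i)^\top$. Write $h'$ also for the vector $(h'(y_i))_i$, and put

$$
\hat\Gamma=\frac1nD_1^\top D_1,\qquad \hat g=\frac1n(D_1^\top h'+D_2^\top\mathbf 1),\qquad \Gamma=\mathbb E[\varphi'\varphi'^\top].
$$

The score matching estimator is $-\hat\Gamma^{-1}\hat g$. We use $\hat\Gamma$ and $\hat g$ as functions of $y$, with the $Z_i$ held fixed.

## 3. Methodology

The procedure has a tuning parameter $\lambda\ge0$. It is zero for dense graphs. If $\lambda=0$, put $\chi=0$. Otherwise let $\chi$ be the odd function with

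$$
\chi(v)=v\quad(0\le v\le\lambda/2),\qquad \chi(v)=\tfrac\lambda2\{1+\tanh(2v/\lambda-1)\}\quad(v>\lambda/2).
$$

This function is $C^2$ and satisfies $|\chi|\le\lambda$, $0<\chi'\le1$, and $|\chi''|\le2/\lambda$. Let $\sigma(v)=v-\chi(v)$, a smooth soft threshold. Both functions act entrywise on vectors.

**Step 1.** For $y\in\mathbb R^n$, solve

$$
\hat\Gamma(y)\,\sigma(v)+\chi(v)=e\tag{2}
$$

for $v$, and set $w=\sigma(v)$ and $u(y)=D_1(y)w/n$.

Let $\mathcal O$ be the set of $y$ at which (2) has a solution with nonsingular Jacobian in $v$. The solution is then unique. This is clear for $\lambda=0$. For $\lambda>0$, two solutions satisfy

$$
(w_1-w_2)^\top\hat\Gamma(w_1-w_2)+(w_1-w_2)^\top\{\chi(v_1)-\chi(v_2)\}=0 .
$$

Both terms are nonnegative, so $\hat\Gamma w_1=\hat\Gamma w_2$. Hence $\chi(v_1)=\chi(v_2)$ and $v_1=v_2$. By the implicit function theorem, $\mathcal O$ is open and $u$ is $C^1$ on it.

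If $Y\notin\mathcal O$, report $\mathbb R$. For $\lambda=0$, this happens only when $D_1(Y)$ has rank less than $s$.

**Step 2.** Set $\tau^2=n\log n$ and $W=n^{3/4}/\log n$, with $n\geq 3$. Independently of the data, draw $\xi$ from $N(0,\tau^2)$ truncated to $(-W,W)$. Solve

$$
\dot y(t)=u(y(t)),\qquad y(0)=Y,
$$

on the maximal interval $\mathcal T\ni0$ on which $y(t)\in\mathcal O$ and $|\xi+t|<W$.

Along this curve, the sufficient statistic $\sum_i\varphi(y_i,Z_i)$ has velocity $D_1^\top u=e-\chi(v)$. For $\lambda=0$ and a coordinate vector $e$, the nuisance statistics are therefore constant. The variable $\xi$ serves only to keep the curve short.

**Step 3.** For a pilot value $\vartheta\in\mathbb R^s$, which plays no role when $\lambda=0$, define

$$
\tilde\beta(y;\vartheta)=\vartheta^\top\chi(v)-u^\top h'-\operatorname{div}u,\qquad b(t)=\tilde\beta(y(t);\vartheta)+\frac{\xi+t}{\tau^2},
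$$

$$
F(\beta)=\frac{\int_{\mathcal T\cap(-\infty,0)}\exp\{\int_0^t(\beta-b(t'))\,dt'\}\,dt}{\int_{\mathcal T}\exp\{\int_0^t(\beta-b(t'))\,dt'\}\,dt}.
$$

Report

$$
\mathcal C_\alpha(\vartheta)=\{\beta:\alpha/2\le F(\beta)\le1-\alpha/2\}.
$$

The integrals are almost surely finite, as shown in Section 4.1. Since $\mathcal T$ is bounded, $F$ decreases continuously and strictly from $1$ to $0$. Thus $\mathcal C_\alpha(\vartheta)$ is an interval.

## 4. Coverage and Length of the Interval

**Theorem 1.** *Let $\lambda\ge0$ and $\vartheta=\theta^*$. Conditionally on $Z_1,\dots,Z_n$ and on $Y\in\mathcal O$, the variable $F(\beta^*)$ is uniform on $(0,1)$.*

*In particular, if $\lambda=0$, the interval does not depend on $\theta^*$ and has coverage at least $1-\alpha$. The coverage equals $1-\alpha$ if $D_1(Y)$ has rank $s$ almost surely.*

To state the conditions for the length, define the seminorm

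$$
[\gamma]_z=\sup_{y}\max_{1\le r\le4}|\partial_y^r\varphi(y,z)^\top\gamma|,
$$

and let $[\gamma]\in\mathbb R^n$ have entries $[\gamma]_{Z_i}$. Fix $\kappa\ge1$.

**Assumption SG.** The functions $\varphi$ and $h$ are $C^4$ and $C^3$ in $y$, and $|h^{(r)}|\le\kappa$ for $r=1,2,3$. For unit vectors $\gamma$,

$$
\mathbb E\exp([\gamma]_Z^2/\kappa^2)\le2,\qquad \gamma^\top\Gamma\gamma\ge\kappa^{-2}.
$$

**Assumption SB.** For unit vectors $\gamma$ and $t>0$, we have $\mathbb P(|\varphi'^\top\gamma|\le t)\le\kappa t^{1/\kappa}$.

The bounds on derivatives are arranged through the weight $\omega$; see Section 4.3. For $\lambda=0$, the procedure is invariant under linear reparametrization, so the assumptions need hold only in some coordinate system. We consider three regimes.

- **(D)** $\lambda=0$, SG holds, and $s\le c_0n$ for a small constant $c_0=c_0(\kappa)$.
- **(D′)** $\lambda=0$, SG and SB hold, and $s\le(1-\epsilon)n$ for a fixed $\epsilon>0$.
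- **(S)** $\lambda=\lambda_0\sqrt{\log s/n}$ for a sufficiently large constant $\lambda_0$, and $s\ge3$. The vector $\theta^*$ is $m$-sparse with $1\le m\le1/(4\lambda)$. SG is required only for $(n/\log s)$-sparse vectors $\gamma$.

Put $x_n=\sqrt n/(8\log^3n)$.

**Theorem 2.** *In each of the three regimes, let $\log(2/\alpha)\le x\le x_n$. With probability at least $1-Ce^{-x}$, both $\tilde\beta(Y;\theta^*)$ and the endpoints of $\mathcal C_\alpha(\theta^*)$ lie within $C\sqrt{x/n}$ of $\beta^*$.*

*On the same event, Euler's method with $N$ steps in each direction computes the endpoints with error at most $Cn^{-1/4}/N$.*

Each Euler step requires one solution of (2), which is a least squares problem when $\lambda=0$.

The threshold $s\approx n$ cannot be improved for intervals that are valid given the $Z_i$. In a Gaussian model with $p-2\ge n$, each column of the covariate matrix lies in the span of the others. The conditional law of $Y$ is then constant along a line of parameters on which $\beta^*$ varies. A conditionally valid interval therefore has infinite expected length.

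### 4.1 Proof of Theorem 1

Condition on the $Z_i$. Let $\pi$ be the density of $\zeta=(Y,\xi)$, and let $\Phi_t$ be the local flow of the field $(u,1)$ on $\mathcal O\times(-W,W)$. Set $\mathcal T(\zeta)=\emptyset$ outside this set. Since $D_1^\top u=e-\chi(v)$,

$$
(u,1)\cdot\nabla\log\pi+\operatorname{div}u=\beta^*-\tilde\beta(y;\theta^*)-\xi/\tau^2 .
$$

Liouville's formula therefore gives

$$
r_t(\zeta):=\frac{\pi(\Phi_t\zeta)\det\nabla\Phi_t(\zeta)}{\pi(\zeta)}=\exp\int_0^t(\beta^*-b(t'))\,dt' .
$$

The map $\Phi_t$ is a diffeomorphism from $\{\zeta:t\in\mathcal T(\zeta)\}$ onto $\{\zeta:-t\in\mathcal T(\zeta)\}$. Hence, for $G\ge0$,

$$
\mathbb E\big[G(\Phi_t\zeta)\,r_t(\zeta)\,1\{t\in\mathcal T\}\big]=\mathbb E\big[G(\zeta)\,1\{-t\in\mathcal T\}\big].\tag{3}
$$

Take $G=1$ and integrate over $t$. This shows that $\mathcal R=\int_{\mathcal T}r_t\,dt$ has expectation at most $2W$, so it is almost surely finite. Changing $\beta$ or $\vartheta$ multiplies the integrand by a bounded factor, so all integrals in Step 3 are finite.

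Write $U(\zeta)=F(\beta^*)$. The identity $r_{t'}(\Phi_t\zeta)=r_{t+t'}(\zeta)/r_t(\zeta)$ gives

$$
\mathcal R(\Phi_t\zeta)=\frac{\mathcal R(\zeta)}{r_t(\zeta)},\qquad U(\Phi_t\zeta)=\frac1{\mathcal R(\zeta)}\int_{t'<t}r_{t'}(\zeta)\,dt'.\tag{4}
$$

For measurable $f\ge0$, apply (3) with $G=f(U)\,r_{-t}/\mathcal R$ and integrate over $t$. The right side becomes $\mathbb E[f(U)1\{Y\in\mathcal O\}]$. By (4), the left side becomes

$$
\mathbb E\int_{\mathcal T}f(U(\Phi_t\zeta))\,\frac{r_t}{\mathcal R}\,dt=\mathbb P(Y\in\mathcal O)\int_0^1f .
$$

This proves the theorem. ∎

### 4.2 Proof of Theorem 2

We use two lemmas.

**Lemma 3.** *Replacing $b$ by $\bar b$ in Step 3 moves each endpoint by at most $\sup_{\mathcal T}|b-\bar b|$. In particular, replacing $\theta^*$ by any $\vartheta$, even a data-dependent one, moves each endpoint by at most $\lambda\|\vartheta-\theta^*\|_1$.*

*Proof.* Increasing $b$ increases the integrand for $t<0$ and decreases it for $t>0$. It therefore increases $F$ and both endpoints. Adding a constant to $b$ shifts both endpoints by that constant. These two facts give the first claim. The second follows from $\|\chi(v)\|_\infty\le\lambda$. ∎

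The next lemma is the main estimate. It is proved in Appendix A.3.

**Lemma 4.** *In each regime, $\|\theta^*\|_2\le C$. There is a constant $r_0>0$ such that, with probability at least $1-Ce^{-\sqrt n}$, the ball $\mathcal B=\{y:\|y-Y\|_4\le r_0\}$ lies in $\mathcal O$, and for $y,\bar y\in\mathcal B$,*

$$
\|u(y)\|_4\le Cn^{-3/4},\qquad \|u(y)-u(\bar y)\|_4\le Cn^{-3/4}\|y-\bar y\|_4,
$$

$$
|\tilde\beta(y;\vartheta)-\tilde\beta(\bar y;\vartheta)|\le C(1+\|\vartheta\|_2)\,n^{-1/4}\|y-\bar y\|_4 .
$$

*In regime (S), $\vartheta$ is required to be $m$-sparse.*

Work on this event. In time $2W$, the curve travels an $\ell_4$ distance of at most $C/\log n$. It stays in $\mathcal B$, so $\mathcal T=(-W-\xi,W-\xi)$. The function $\ell(t)=\log r_t$ has derivative $\beta^*-b(t)$, which is $M/n$-Lipschitz for a constant $M$.

Put $t_1=\sqrt{nx}$. Except with probability $2e^{-x}$, we have $|\xi|\le\tau\sqrt{2x}\le W/2$. Then $\pm t_1\in\mathcal T$.

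By (3) with $G=1$ and Markov's inequality, $\ell(\pm t_1)\le x$ except with probability $2e^{-x}$. Since $|\ell(\pm t_1)\mp t_1\dot\ell(0)|\le Mx/2$, it follows that

$$
t_1|\dot\ell(0)|\le(1+M/2)x,\qquad \ell(\pm t_1)\ge-(1+M)x .
$$

The first inequality and $|\xi|/\tau^2\le\sqrt{2x/n}$ give the bound on $\tilde\beta(Y;\theta^*)$.

Next apply (3) with $G=1\{1-U<e^{-(2+M)x}\}$. By Theorem 1, the right side is at most $e^{-(2+M)x}$. Since $r_{t_1}\ge e^{-(1+M)x}$, we conclude that, except with further probability $e^{-x}$,

$$
\int_{t>t_1}r_t\,dt=\mathcal R\,\{1-U(\Phi_{t_1}\zeta)\}\ge\mathcal R\,e^{-(2+M)x}.
$$

For $d=(3+M)\sqrt{x/n}$, this yields

$$
F(\beta^*+d)\le\frac{\mathcal R}{e^{dt_1}\int_{t>t_1}r_t\,dt}\le e^{-x}\le\frac\alpha2 .
$$

So the upper endpoint is at most $\beta^*+d$. The symmetric argument shows that the lower endpoint is at least $\beta^*-d$.

Finally, consider Euler's method with step at most $2W/N$. Its iterates stay in $\mathcal B$. Lemma 4 and Gronwall's inequality bound the $\ell_4$ error of the piecewise constant path by $C/N$. The error in $b$ is then at most $Cn^{-1/4}/N$, and Lemma 3 applies. ∎

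### 4.3 Theoretical Results for Non-negative Data

We verify the assumptions in a model with an intractable normalizing constant and an arbitrary graph. Let

$$
p(x)\propto\exp(-x^\top\Omega x/2+b_0^\top x),\qquad x\in\mathbb R_+^p .
$$

Suppose that the eigenvalues of $\Omega$ and the means $\bar x_j=\mathbb EX_j$ lie in a fixed compact subset of $(0,\infty)$. Take $\omega(x)=x/(1+x^2)$, that is, $y=\log x_a+x_a^2/2$. Then $h=\log\omega$, and we may take

$$
\varphi=\big(x_a,\ (x_a-\bar x_a)^2/2,\ (x_a(x_j-\bar x_j))_{j\ne a}\big),\qquad \varphi'^\top\gamma=\omega(x_a)\Big\{\gamma_0+\sum_j\gamma_j(x_j-\bar x_j)\Big\}.
$$

Bounded rational functions on $[0,\infty)$ are closed under $\omega\partial_x$. Hence the derivatives of $h$ are bounded, and for unit $\gamma$,

$$
[\gamma]_Z\le C\Big(1+\Big|\sum_{j\ne a}\gamma_j(X_j-\bar x_j)\Big|\Big).
$$

The right side is sub-Gaussian by strong log-concavity.

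For the lower bounds, recall that an affine function $f$ of a log-concave vector satisfies $\mathbb P\{|f|\le t(\mathbb Ef^2)^{1/2}\}\le Ct$ (Carbery and Wright, 2001). With Markov's inequality, this gives $\mathbb P\{\omega(X_j)\le t\}\le Ct$, and hence $\mathbb E\omega(X_j)\ge c$.

For unit $\gamma\in\mathbb R^p$, let $f_j=\gamma_j\omega(x_j)$ and $T=\operatorname{div}f+f\cdot\nabla\log p$. Integration by parts gives

$$
\mathbb ET=0,\qquad \mathbb E[T\gamma^\top X]=-\sum_j\gamma_j^2\,\mathbb E\omega(X_j),\qquad \mathbb ET^2=\mathbb E\Big[f^\top\Omega f+\sum_j(\partial_jf_j)^2\Big]\le C .
$$

By Cauchy–Schwarz, $\operatorname{Var}(\gamma^\top X)\ge c$. Applying the small-ball bounds to the two factors of $\varphi'^\top\gamma$ now gives $\mathbb P(|\varphi'^\top\gamma|\le t)\le C\sqrt t$. Thus SG and SB hold.

By invariance, the means need not be known when $\lambda=0$. In regime (S), they can be estimated from a held-out half of the sample. With probability at least $1-e^{-n}$, the error is then bounded in all $(n/\log s)$-sparse unit directions, which preserves SG.

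## 5. Sparse Graphs with More Nodes than Observations

When $\lambda>0$, the nuisance statistics drift along the curve, and a pilot estimate is needed. Lemma 3 controls its effect in terms of its $\ell_1$ error. We bound that error using the intervals themselves.

Let $m$ be an upper bound on $\|\theta^*\|_0$, and suppose $4m\lambda\le1$. Write $\tilde\beta_j$ and $\mathcal C^j$ for the objects of Section 3 when $e$ is the $j$th coordinate vector. If Step 1 fails for some $j$, report $\mathbb R$. Otherwise put

$$
\varrho(\vartheta)=\max_j|\vartheta_j-\tilde\beta_j(Y;\vartheta)| .
$$

Minimize $\|\vartheta\|_1+4m\varrho(\vartheta)$, which is a linear program. Obtain $\hat\theta$ by keeping the $m$ largest entries, in absolute value, of a minimizer. Let

$$
\hat\epsilon=\max_{j\le s}\max\{|\beta-\hat\theta_j|:\beta\in\mathcal C^j_{\alpha/(2s)}(\hat\theta)\},
$$

and report

$$
\bar{\mathcal C}_\alpha=\mathcal C_{\alpha/2}(\hat\theta)+[-4m\lambda\hat\epsilon,\ 4m\lambda\hat\epsilon].
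$$

**Theorem 5.** *For every $m$-sparse $\theta^*$, and without Assumptions SG or SB, $\mathbb P(\beta^*\in\bar{\mathcal C}_\alpha)\ge1-\alpha$.*

*In regime (S), if $\log(4/\alpha)\le x\le x_n-\log s$, then with probability at least $1-Ce^{-x}$,*

$$
\operatorname{length}(\bar{\mathcal C}_\alpha)\le C\Big(\sqrt{\frac xn}+\frac{m\log s}n\Big).
$$

*Proof.* Let $\Delta=\|\hat\theta-\theta^*\|_1$. By Theorem 1, with probability at least $1-\alpha$, the intervals $\mathcal C_{\alpha/2}(\theta^*)$ and $\mathcal C^j_{\alpha/(2s)}(\theta^*)$, $j\le s$, all cover their targets. Lemma 3 then gives $\|\hat\theta-\theta^*\|_\infty\le\hat\epsilon+\lambda\Delta$. The difference $\hat\theta-\theta^*$ is $2m$-sparse, so

$$
\Delta\le2m(\hat\epsilon+\lambda\Delta),\qquad\text{and hence}\qquad\Delta\le4m\hat\epsilon .
$$

A second use of Lemma 3 proves coverage.

For the length, let $\bar\theta$ be the minimizer and $d=\bar\theta-\theta^*$. Put $\bar\varrho=\varrho(\bar\theta)$ and $\varrho^*=\varrho(\theta^*)$. Optimality and the definition of $\tilde\beta_j$ give, respectively,

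$$
\|d\|_1\le2m\|d\|_\infty+4m(\varrho^*-\bar\varrho),\qquad \|d\|_\infty\le\lambda\|d\|_1+\bar\varrho+\varrho^* .
$$

Since $\lambda\le1/(4m)$, these imply $\|d\|_\infty\le4\varrho^*$. Thresholding at most doubles this error. Thus $\|\hat\theta-\theta^*\|_\infty\le8\varrho^*$ and $\Delta\le16m\varrho^*$.

Apply Theorem 2 to each coordinate with $x+\log s$ in place of $x$. Together with Lemma 3, it gives $\varrho^*+\hat\epsilon\le C\sqrt{(x+\log s)/n}$ with probability at least $1-Ce^{-x}$. Applying both results to the target bounds the length by

$$
C\sqrt{x/n}+Cm\lambda\sqrt{(x+\log s)/n}.
$$

This is of the stated order because $m\lambda\le1/4$. ∎

The order $n^{-1/2}+m\log p/n$ is the minimax estimation rate for an entry of a sparse Gaussian precision matrix when $p\ge m^\nu$, $\nu>2$ (Ren et al., 2015). No condition on the sparsity or $\ell_1$ norm of $\Gamma^{-1}$ was used.

## 6. Simultaneous Inference

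The guarantees hold at very small levels, so a Bonferroni correction suffices.

**Corollary 6.** *Compute the interval of Theorem 1 with $\lambda=0$, or that of Theorem 5, for every edge parameter at level $\alpha/(Lp^2)$. The intervals cover simultaneously with probability at least $1-\alpha$.*

*Suppose that each node is in the corresponding regime and that $\log(p/\alpha)\le cx_n$. Then, with probability at least $1-\alpha/p$, all lengths are at most $C\sqrt{\log(p/\alpha)/n}$.*

*Proof.* Use a union bound with $x=C\log(p/\alpha)$. In regime (S), note that $m\log s/n\le C\sqrt{\log s/n}$. ∎

This gives finite-sample procedures for three tasks considered by Yu, Gupta, and Kolar (2020).

- *Testing for an isolated node.* Reject if an interval for an incident edge excludes zero.
- *Support recovery.* Select the edges with an interval that excludes zero. The familywise error is at most $\alpha$. On the events of Corollary 6, every parameter larger in magnitude than the length bound is detected.
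- *Comparing two graphs.* Subtract the two bands computed at level $\alpha/2$.

The range of $\log p$ is $\sqrt n$ up to logarithmic factors. The multiplier bootstrap analysis in that paper requires $\log^7(pn)=o(n^{1-\epsilon})$.

## 7. Asymptotic Efficiency

Consider a sequence of models with fixed $\kappa$ and $s=o(n)$. Let $w^*=\Gamma^{-1}e$ and

$$
V=\mathbb E\{\mathcal A(\varphi'^\top w^*)\}^2 .
$$

In fixed dimension, $V$ is the asymptotic variance of the score matching estimator of $\beta^*$. Let $z_{\alpha/2}$ be the upper $\alpha/2$ normal quantile.

**Theorem 7.** *Suppose that $\lambda=0$, SG holds, $s=o(n)$, and $V\ge c$. Write $\tilde\beta=\tilde\beta(Y;0)$. Then $\sqrt{n/V}(\tilde\beta-\beta^*)\to_DN(0,1)$, and the endpoints of $\mathcal C_\alpha$ are*

$$
\tilde\beta\pm z_{\alpha/2}\sqrt{V/n}+o_P(n^{-1/2}).
$$

Score matching is generally inefficient, but the flow can be redirected to remove this loss. Let $\mathcal I=\mathbb E\operatorname{Cov}(\varphi\mid Z)$ be the Fisher information of the node-conditional likelihood.

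**Assumption F.** We have $\varphi(y,z)=\Xi(z)^\top B(y)$. The function $h$ and the vector-valued function $B$ do not depend on $n$, and the derivatives of $B$ of orders one to four are bounded. For unit $\gamma$,

$$
\mathbb E\exp(\|\Xi(Z)\gamma\|_2^2/\kappa^2)\le2,\qquad \mathbb E\|\operatorname{Cov}(B\mid Z)\|^2\le\kappa .
$$

As $n$ varies, $\eta(Z)=\Xi(Z)\theta^*$ is tight in the interior $\mathcal N$ of the natural parameter space of $\exp(\eta^\top B+h)$.

The model of Section 4.3 satisfies F with $B=(x_a,x_a^2)$. There $\eta_1$ is sub-Gaussian, $\eta_2=-\Omega_{aa}/2$, and $\|\operatorname{Cov}(B\mid Z)\|\le C(1+\eta_1^4)$.

**Theorem 8.** *Suppose that SG and F hold, $\|e\|_2=1$, and $s=o(n)$. Fix $\epsilon>0$. One can construct one additional sufficient statistic from $o(n)$ held-out observations such that the procedure with $\lambda=0$, applied to the enlarged model, has finite-sample coverage at least $1-\alpha$. With probability tending to one, its length is at most*

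$$
2z_{\alpha/2}\sqrt{(e^\top\mathcal I^{-1}e+\epsilon)/n}.
$$

Both theorems are proved in the appendix.

## 8. Conclusion

An intractable normalizing constant does not prevent exact inference on the edges of a continuous pairwise graphical model. Conditioning on one integral curve removes it, and retains enough information for root-$n$ intervals up to proportional dimension.

The results have several limits. The length bounds require sub-Gaussian envelopes. For sub-exponential statistics, as in the exponential and normal conditionals models, we have proved only coverage. Efficiency is relative to the node-conditional likelihood, which can be less informative than the joint likelihood. The intervals are randomized through $\xi$, although this has no first-order effect in Theorem 7. The construction does not apply to discrete data, and we report no numerical experiments.

## Appendix A. Technical Proofs

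Put $k=s$ in regimes (D) and (D′). In regime (S), put $k=\lceil C_1^2/\lambda^2\rceil$, where $C_1=4(1+4C_0^2)$ and $C_0$ is the constant in Lemma 9. In (D) and (S), $C_0$ depends only on $\kappa$. A large $\lambda_0$ therefore makes $k\log(3s)/n$ as small as needed. In (S) we also have $m\le k$ and $\lambda\ge n^{-1/2}$.

### A.1 The Design

**Lemma 9.** *There are constants $C_0\ge1$ and $\delta>0$ such that, with probability at least $1-Ce^{-cn}$, for all $k$-sparse $\gamma$ and all sets $I$ of at most $\delta n$ rows,*

$$
\|[\gamma]\|_2\le C_0\sqrt n\,\|\gamma\|_2,\qquad \|(D_1(Y)\gamma)_{I^c}\|_2\ge\sqrt n\,\|\gamma\|_2/C_0 .\tag{5}
$$

*Proof.* For fixed unit $\gamma$, SG gives $\|[\gamma]\|_2^2\le4\kappa^2n$ except with probability $e^{-3n}$. Take $1/2$-nets on all supports of size $k$. Together they have at most $e^{2n}$ points. Since $\gamma\mapsto\|[\gamma]\|_2$ is a seminorm, the first bound follows.

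In (D) and (S), the Paley–Zygmund inequality gives $\mathbb P\{|\varphi'^\top\gamma|\ge1/(2\kappa)\}\ge4\delta$ for some $\delta=\delta(\kappa)$. Except with probability $e^{-\delta n/2}$, at least $2\delta n$ rows satisfy this inequality. After deleting $\delta n$ rows, the norm is still at least $\sqrt{\delta n}/(2\kappa)$. A net of small constant mesh and the first bound finish these cases.

For (D′), write $f_i=\varphi'(Y_i,Z_i)$. It suffices to show

$$
\lambda_{\min}\Big(\sum_{i\le n}f_if_i^\top\Big)\ge cn\quad\text{with probability at least }1-Ce^{-cn}.\tag{6}
$$

Indeed, we can apply (6) with $\epsilon/2$ to every complement $I^c$ and take a union bound, choosing $\delta$ small.

Let $Q\succ0$. If $f_1^\top Qf_1\le t^2\operatorname{tr}Q/2$, then the unit eigenvectors $\gamma$ with $|f_1^\top\gamma|\le t$ carry at least half the trace. By SB and Markov's inequality, there is therefore $t_0>0$ such that

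$$
\mathbb P(f_1^\top Qf_1\le t_0\operatorname{tr}Q)\le\epsilon/8\quad\text{for all }Q\succ0.\tag{7}
$$

Let $n_1=\lceil(1-\epsilon/2)n\rceil$ and $G=\sum_{i\le n_1}f_if_i^\top+\delta_1n\,\mathrm{Id}$, where $\delta_1>0$ is chosen below. Put $q=f_1^\top(G-f_1f_1^\top)^{-1}f_1$. The Sherman–Morrison formula gives $n_1\mathbb E[q/(1+q)]\le s$. Hence $\mathbb E[1/(1+q)]\ge\epsilon/2$ and $\mathbb P(q\le4/\epsilon)\ge\epsilon/4$.

By (7), $\operatorname{tr}G^{-1}\le T:=4/(\epsilon t_0)$ with probability at least $\epsilon/8$. Replacing one row changes this trace by at most $1/(\delta_1n)$. McDiarmid's inequality upgrades the bound to $\operatorname{tr}G^{-1}\le3T$ with probability at least $1-e^{-cn}$.

Now add the remaining rows one at a time. Set

$$
\delta_2=\min\{1/(6T),\ t_0/(1+24\kappa^2T)\}.
$$

Suppose the current matrix $G\succ0$ has $\operatorname{tr}G^{-1}\le3T$, and put $\bar G=G-\delta_2\mathrm{Id}\succeq G/2$. For a new row $f$,

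$$
\operatorname{tr}(\bar G+ff^\top)^{-1}-\operatorname{tr}G^{-1}\le\delta_2\operatorname{tr}\bar G^{-2}-\frac{f^\top\bar G^{-2}f}{1+f^\top\bar G^{-1}f}.
$$

We have $\mathbb Ef^\top\bar G^{-1}f\le6\kappa^2T$. By (7) and Markov's inequality, the right side is nonpositive with probability at least $1/2$. In that case update $G$ to $\bar G+ff^\top$. Otherwise update it to $G+ff^\top$. Either update preserves positivity and the trace bound.

With probability at least $1-e^{-cn}$, the first case occurs at least $\epsilon n/8$ times. The smallest eigenvalue in (6) is then at least $\delta_2\epsilon n/8-\delta_1n$. Choose $\delta_1=\delta_2\epsilon/16$. ∎

### A.2 The Solution of Step 1

Let $A$ be the support of $w$ in regime (S), and let $A=\{1,\dots,s\}$ otherwise. The Jacobian of (2) is

$$
J=\hat\Gamma S+\mathrm{Id}-S,\qquad S=\operatorname{diag}\sigma'(v).
$$

The diagonal matrix $S$ has entries in $[0,1]$ and vanishes off $A$.

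**Lemma 10.** *Suppose that $\sqrt n\|\gamma\|_2/(2C_0)\le\|D\gamma\|_2\le C_0\sqrt n\|\gamma\|_2$ for all $k$-sparse $\gamma$. Then (2) with $\hat\Gamma=D^\top D/n$ has a solution with $\|w\|_2\le C$. The matrix $J$ is nonsingular and $\|J_{AA}^{-1}\|\le C$. In regime (S), $|A|\le k/4$.*

*Proof.* The case $\lambda=0$ is immediate. For $\lambda>0$, let $P$ be the even convex function with $P(0)=0$ and $P'=\chi\circ\sigma^{-1}$ away from zero. Then $P(t)\ge\lambda|t|/2$. Write $q=\|Dw\|_2/\sqrt n$. If $w$ minimizes

$$
q^2/2-e^\top w+\sum_jP(w_j),
$$

then $v=w+e-\hat\Gamma w$ solves (2).

Split an arbitrary $w$ into blocks of $k$ entries in decreasing order of magnitude. The blocks after the first have $\ell_2$ norms summing to at most $\|w\|_1/\sqrt k$. Hence

$$
\|w\|_2\le2C_0q+(1+2C_0^2)\|w\|_1/\sqrt k\le2C_0q+\lambda\|w\|_1/4 .
$$

The objective is therefore at least $q^2/2-2C_0q+\lambda\|w\|_1/4$, so a minimizer exists. Its value is nonpositive, which gives $q\le4C_0$ and $\|w\|_2\le10C_0^2$.

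On $A$ we have $|(e-\hat\Gamma w)_j|\ge\lambda/2$. Any subset of $A$ of size $j\le k$ thus satisfies $\lambda\sqrt j/2\le1+C_0q\le C_1/4$. This forces $j\le k/4$, and hence $|A|\le k/4$.

The columns of $J$ outside $A$ are those of the identity, so it remains to consider $J_{AA}$. If $J_{AA}\gamma=d$, then $(S\gamma)^\top d\ge\|S\gamma\|_2^2/(4C_0^2)$. Thus $\|S\gamma\|_2\le C\|d\|_2$. Since $\gamma=d+S\gamma-\hat\Gamma_{AA}S\gamma$, we also get $\|\gamma\|_2\le C\|d\|_2$. ∎

**Lemma 11.** *With probability at least $1-Ce^{-\sqrt n}$, the solution at $Y$ satisfies $\|[w]\|_4\le Cn^{1/4}$.*

*Proof.* For $|I|\le\delta n$, let $w^I$ be the solution after the rows in $I$ are set to zero. Put $w^I=0$ if the resulting matrix violates the hypothesis of Lemma 10. Then $w^I$ is independent of the rows in $I$, and $\|w^I\|_2\le C$.

Work on the event (5), and put $d=w-w^I$. Subtract the two versions of (2) and take the inner product with $d$. Monotonicity of $\sigma$ and $\chi$ gives

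$$
\|D_1d\|_2^2\le-(D_1d)_I^\top(D_1w^I)_I .
$$

Thus $\|D_1d\|_2\le\|[w^I]_I\|_2$. Since $d$ is $k$-sparse, (5) yields

$$
\|[w]_I\|_2\le\|[w^I]_I\|_2+\|[d]\|_2\le(1+C_0^2)\|[w^I]_I\|_2 .
$$

By independence and SG, $\mathbb E\exp(\|[w^I]_I\|_2^2/C)\le2^{|I|}$. Take a union bound over $I$. Except with probability $e^{-\sqrt n}$, all sets of size $j\le\delta n$ satisfy

$$
\|[w^I]_I\|_2^2\le C\{j\log(3n/j)+\sqrt n\}.
$$

The square of the $j$th largest entry of $[w]$ is therefore at most $C\{\log(3n/j)+\sqrt n/j\}$. By monotonicity in $j$, this extends to all $j\le n$ with a larger $C$. Squaring and summing gives $\|[w]\|_4^4\le Cn$. ∎

### A.3 Proof of Lemma 4

The identity $\mathbb E\,\mathcal A(\varphi'^\top\theta^*)=0$ gives

$$
\theta^{*\top}\Gamma\theta^*=-\mathbb E[\theta^{*\top}(\varphi'h'+\varphi'')]\le C\|\theta^*\|_2 .
$$

Hence $\|\theta^*\|_2\le C$.

Work on the events of Lemmas 9 and 11, and set $r_0=1/(2C_0^2)$. For $y\in\mathcal B$,

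$$
\|(D_1(y)-D_1(Y))\gamma\|_2\le r_0\|[\gamma]\|_2 .
$$

So Lemma 10 applies throughout $\mathcal B$, and $\mathcal B\subset\mathcal O$.

Fix $y\in\mathcal B$ and a direction $\dot y$. Dots denote directional derivatives. Put $\nu=\|\dot y\|_4$, so that $\|\dot y\|_2\le n^{1/4}\nu$. We repeatedly use that the columns $A$ of $D_r(y)$, for $r\le4$, have operator norm at most $C_0\sqrt n$.

**The field.** Let $R=SJ^{-1}$. Since $SJ=J^\top S$, the matrix $R$ is symmetric. It is supported on $A\times A$ and has norm at most $C$. Differentiating (2) gives

$$
\dot v=-J^{-1}\dot{\hat\Gamma}w,\qquad \dot w=-R\dot{\hat\Gamma}w,\qquad n\dot{\hat\Gamma}=D_1^\top\operatorname{diag}(\dot y)D_2+D_2^\top\operatorname{diag}(\dot y)D_1 .
$$

Write $\rho=\|[w]\|_4$. Hölder's inequality gives $\|\dot y\circ[w]\|_2\le\nu\rho$. Also $\dot v_A=-J_{AA}^{-1}(\dot{\hat\Gamma}w)_A$. Therefore

$$
\|\dot v_A\|_2+\|\dot w\|_2\le Cn^{-1/2}\nu\rho,\qquad \|[\dot w]\|_4\le\|[\dot w]\|_2\le C\nu\rho .\tag{8}
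$$

Gronwall's inequality along segments from $Y$, together with Lemma 11, shows that $\rho\le Cn^{1/4}$ throughout $\mathcal B$. For $r=1,2$, it follows that

$$
\|D_rw\|_2\le C\sqrt n,\qquad \|(D_rw)^{\cdot}\|_2\le\|\dot y\circ[w]\|_2+\|[\dot w]\|_2\le Cn^{1/4}\nu .\tag{9}
$$

Since $u=D_1w/n$, the two claims about $u$ follow.

**The divergence.** Put $H^{(r)}=D_1RD_r^\top/n$. Applying the formula for $\dot w$ in each coordinate direction gives $\operatorname{div}u=\mathbf 1^\top D_2w/n-\Lambda$, where

$$
\Lambda=\frac1n\sum_i\{H^{(1)}_{ii}(D_2w)_i+H^{(2)}_{ii}(D_1w)_i\}.
$$

Consequently

$$
\tilde\beta(y;\vartheta)=e^\top\vartheta-w^\top(\hat\Gamma\vartheta+\hat g)+\Lambda .\tag{10}
$$

Thus $\tilde\beta$ is a debiased score matching estimator with a leverage correction. By (9), the derivative of

$$
w^\top(\hat\Gamma\vartheta+\hat g)=\frac1n\{(D_1w)^\top(D_1\vartheta+h')+\mathbf 1^\top D_2w\}
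$$

is at most $C(1+\|\vartheta\|_2)n^{-1/4}\nu$ in absolute value.

**The leverage correction.** Let $\mu\sqrt n$ be the supremum of $[\gamma]_{Z_i}$ over all $i$ and all $k$-sparse unit $\gamma$. By (5), $\mu\le C_0$. We have

$$
|H_{ii}^{(r)}|\le C\mu^2,\qquad \|(\dot D_r)_{\cdot A}\|_F\le\mu n^{3/4}\nu,\qquad \|\dot{\hat\Gamma}_{AA}\|_F\le C\mu n^{1/4}\nu .
$$

If $\lambda=0$, then $\dot S=0$. Otherwise $\dot S$ is supported on $A$, and (8) gives

$$
\|\dot S\|_F\le2\|\dot v_A\|_2/\lambda\le Cn^{1/4}\nu .
$$

Differentiate $R=SJ^{-1}$ and use $\mathrm{Id}-R(\hat\Gamma-\mathrm{Id})=J^{-\top}$. This gives

$$
\dot R=-R\dot{\hat\Gamma}R+J^{-\top}\dot SJ^{-1}.
$$

The rows $A$ of $J^{-1}$ are supported on $A$, so $\dot R$ is supported on $A\times A$. With $\bar\mu=\mu+1\{\lambda>0\}$, we obtain

$$
\|\dot R\|_F\le C\bar\mu n^{1/4}\nu,\qquad \|\dot H^{(r)}\|_F\le C\bar\mu n^{1/4}\nu .
$$

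Cauchy–Schwarz and (9) now yield

$$
|\dot\Lambda|\le\frac Cn\big(\bar\mu n^{1/4}\nu\cdot\sqrt n+\mu^2\sqrt n\cdot n^{1/4}\nu\big)\le C\bar\mu n^{-1/4}\nu .\tag{11}
$$

The ball $\mathcal B$ is convex, so these derivative bounds imply the stated Lipschitz bounds. ∎

### A.4 Proof of Theorem 7

We first show that $n\dot b(t)=V+o_P(1)$ uniformly on $\mathcal T$. All estimates below are uniform in $t$. Put $g=\mathcal A\varphi'$ and $\bar g=n^{-1}\sum_ig(y_i,Z_i)$. By (10),

$$
\tilde\beta=\beta^*-w^\top\bar g+\Lambda .
$$

Along the curve, $\nu\le Cn^{-3/4}$ and $\|y(t)-Y\|_\infty\le C/\log n$. A net argument gives $\mu^2=O_P((s+\log n)/n)$. By (11), $n\dot\Lambda=o_P(1)$.

At $t=0$, both $\bar g$ and $(\hat\Gamma-\Gamma)w^*$ are centered averages with mean squared norm at most $Cs/n$. For $r=1,2$, we have

$$
|\gamma^\top\partial_y^rg|\le C[\gamma]_z(1+[\theta^*]_z).
$$

So (5) shows that $\bar g$ and $\hat\Gamma$ change by at most $C/\log n$ in norm along the curve. Hence $\|\bar g\|_2=o_P(1)$ and $\|w-w^*\|_2=o_P(1)$. By (8), $n\dot w^\top\bar g=o_P(1)$.

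The remaining term is

$$
n\,w^\top\dot{\bar g}=\frac1n\sum_i(\varphi'^\top w)(g'^\top w)\Big|_{(y_i(t),Z_i)} .
$$

Replacing $w$ by $w^*$ changes it by at most

$$
\frac Cn\,\|\mathbf 1+[\theta^*]\|_4\,\big(\|[w]\|_4+\|[w^*]\|_4\big)\,\|[w-w^*]\|_2=o_P(1).
$$

Replacing $y(t)$ by $Y$ then changes it by $O_P(1/\log n)$. Put $f=\varphi'^\top w^*$. By Chebyshev's inequality and integration by parts, the resulting average equals

$$
\mathbb E[f(\mathcal Af)']+o_P(1)=-V+o_P(1).
$$

Since $n/\tau^2\to0$, the claim about $\dot b$ follows.

Also $b(0)=\tilde\beta+o_P(n^{-1/2})$. Rescale time by $\sqrt{n/V}$. The rescaled interval $\mathcal T$ tends to $\mathbb R$, and dominated convergence gives

$$
F\big(\tilde\beta+z\sqrt{V/n}\big)\to_P\frac{\int_{-\infty}^0e^{zt-t^2/2}\,dt}{\int_{\mathbb R}e^{zt-t^2/2}\,dt}=\mathbb P\{N(0,1)>z\}.
$$

The convergence is uniform in $z$ by monotonicity. This gives the endpoints. Since $F(\beta^*)$ is uniform by Theorem 1, it also gives the asymptotic normality. ∎

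### A.5 Proof of Theorem 8

Let $\varphi^c=\varphi-\mathbb E[\varphi\mid Z]$. Assumption F gives $\|\mathcal I\|\le C$. The identity $\gamma^\top\Gamma\gamma=-\mathbb E[(\gamma^\top\varphi^c)\mathcal A(\gamma^\top\varphi')]$ and Cauchy–Schwarz give $\mathcal I\succeq c\,\mathrm{Id}$. Fix a small $\epsilon_1>0$.

**Approximating the efficient score.** For $\eta\in\mathcal N$, let $q_\eta$ and $\mathcal A_\eta$ be the corresponding density and operator. The functions $\mathcal A_\eta f$, $f\in C_c^\infty(\mathbb R)$, are dense among the centered functions in $L^2(q_\eta)$. Indeed, a function orthogonal to all of them has zero weak derivative.

For fixed vector-valued $f$, the $L^2(q_\eta)$ norm of $\mathcal A_\eta f+B-\mathbb E_\eta B$ is continuous in $\eta$. Given a compact $\mathcal K\subset\mathcal N$, a partition of unity therefore provides a smooth, compactly supported $f(y,\eta)$ for which this norm is at most

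$$
\epsilon_1+\{\operatorname{tr}\operatorname{Cov}_\eta B\}^{1/2}\,1\{\eta\notin\mathcal K\}.
$$

Put $\phi(y,z)=\Xi(z)^\top f(y,\eta(z))$. By tightness and Hölder's inequality, we can choose $\mathcal K$ independently of $n$ so that

$$
\mathbb E\{\gamma^\top(\mathcal A\phi+\varphi^c)\}^2\le C\epsilon_1^2\quad\text{for all unit }\gamma .
$$

It follows that $Q=\mathbb E[\varphi'\phi^\top]=-\mathbb E[\varphi^c(\mathcal A\phi)^\top]$ satisfies $\|Q-\mathcal I\|\le C\epsilon_1$. The function $a=\phi^\top Q^{-1}e$ then obeys

$$
\mathbb E[a\varphi']=e,\qquad c\le\mathbb E(\mathcal Aa)^2\le e^\top\mathcal I^{-1}e+C\epsilon_1 .\tag{12}
$$

The lower bound follows from $1=-\mathbb E[(\mathcal Aa)\,e^\top\varphi^c]$. The constants so far do not depend on $\epsilon_1$.

**Estimating $a$.** Hold out two batches of size $\lceil\sqrt{ns}\rceil$. This size is $o(n)$, and its ratio to $s$ diverges. Score matching on the first batch gives $\check\theta$ with $\|\check\theta-\theta^*\|_2=o_P(1)$.

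Define $\hat\phi$ by replacing $\eta(z)$ with $\Xi(z)\check\theta$. Let $\hat Q$ be the average of $\varphi'\hat\phi^\top$ over the second batch, and set $\hat a=\hat\phi^\top\hat Q^{-1}e$. Set $\hat a=0$ if an inverse does not exist. Let $\hat e_0$ be $\epsilon_1^2$ plus the average of $\hat a^2$ over the second batch.

The function $f$ has bounded derivatives, and $\varphi'$ and $\hat\phi$ are sub-Gaussian vectors. Concentration of their sample covariances in operator norm gives $\|\hat Q-Q\|=o_P(1)$ and $\hat e_0=\mathbb Ea^2+\epsilon_1^2+o_P(1)$. Likewise, $\hat a-a$ and $\hat a'-a'$ tend to zero in $L^4$, in probability.

**Enlarging the model.** Condition on the held-out data. Append an independent random sign $\varsigma_i$ to each remaining $Z_i$. Add a statistic $\varphi_0$ with

$$
\varphi_0'=\hat a+\epsilon_1\varsigma,
$$

whose true coefficient is zero. Use the target vector $\bar e=(\hat e_0,e)$. The target is still $\beta^*$, so Theorem 1 gives coverage.

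The enlarged model has

$$
\mathbb E(\gamma_0\varphi_0'+\gamma^\top\varphi')^2=\epsilon_1^2\gamma_0^2+\mathbb E(\gamma_0\hat a+\gamma^\top\varphi')^2 .
$$

It therefore satisfies SG, with a constant depending on $\epsilon_1$, with probability tending to one. By (12), its matrix $\bar\Gamma$ satisfies $\bar\Gamma(1,0)^\top=\bar e+o_P(1)$. Hence $\bar\Gamma^{-1}\bar e=(1,0)^\top+o_P(1)$, and its variance parameter is

$$
\mathbb E(\mathcal Aa)^2+\epsilon_1^2\,\mathbb E\psi^2+o_P(1)\le e^\top\mathcal I^{-1}e+C\epsilon_1+o_P(1).
$$

Apply Theorem 7 conditionally to the remaining $n-o(n)$ observations, after rescaling $\bar e$ to have norm at most one. Taking $\epsilon_1$ small completes the proof. ∎
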